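\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\oo}{\mathfrak o}
\newcommand{\Kb}{{\overline K}}
\newcommand{\Kt}{{\widetilde K}}
\newcommand{\kt}{{\tilde k}}
\newcommand{\Xt}{{\widetilde X}}
\newcommand{\Ft}{{\widetilde F}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\no}{n$^{\mathrm o}$}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
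\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cores}{cores}
\title{Zero-cycles over a local field:\\ vanishing curves and universal norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Fix a prime $p$ and a $p$-adic field $K$, with ring of integers $\oo$ and residue field $k$. Inside an algebraic closure $\Kb$ lies the maximal unramified extension $\Kt$, with residue field $\kt$. Put $\Gamma=\Gal(\Kb|K)$ and $I=\Gal(\Kb|\Kt)$.

Consider a regular scheme $X$, projective and flat over $\oo$, whose generic fibre $X_K$ is geometrically integral of dimension $d\ge1$. We write $A_0(X_K)$ for its Chow group of zero-cycles and $A_0(X_K)_0$ for the part of degree~$0$. Let $S$ be the set of irreducible components of $X_\kt$. Intersecting the closure of a zero-cycle with these components gives a homomorphism
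\begin{equation}\label{gamma}
\gamma:A_0(X_K)\longrightarrow B(X)=\Coker\bigl(A_1(X_k)\to\Hom_k(\Z^S,\Z)\bigr).
\end{equation}

For a geometrically rational surface, the work of Bloch \cite{Bl}, Colliot-Th\'el\`ene and Sansuc \cite{CTS} and Colliot-Th\'el\`ene \cite{CT} shows that $A_0(X_K)_0$ is finite. Developing an idea of Bloch, Dalawat \cite{Da} proved that $\gamma$ is bijective for such a surface, provided that $I$ acts trivially on $\Pic X_\Kb$. In any dimension, the prime-to-$p$ part of $A_0(X_K)$ has since been related to the \'etale cohomology of the closed fibre by Saito and Sato \cite{SS1} and by Esnault and Wittenberg \cite{EW}. The result closest to ours is another theorem of Saito and Sato \cite{SS2}, due away from $p$ to Colliot-Th\'el\`ene and Saito \cite{CTSa}: for any geometrically rational surface, $A_0(X_K)_0$ is dual to $\Br X_K/(\Br K+\Br X)$. One is then left to decide which Brauer classes extend to $X$. At $p$ this is a question of wild ramification, which they settle for a family of diagonal cubic surfaces.

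\emph{Our aim is to compute $A_0(X_K)_0$ from the curves on the closed fibre for every geometrically rational surface, whatever the action of inertia, and to identify the kernel of $\gamma$ for every $X$, whatever its dimension.}

Here is the formula for such a surface. Let $M$ be the group of $1$-cycles on $X_\kt$ modulo algebraic equivalence. It is finitely generated and depends only on the reduced closed fibre. Reduction of curves gives a $\Gamma$-equivariant map $\spe:\Pic X_\Kb\to M$. Passing to coinvariants, we obtain
\begin{equation}\label{main}
A_0(X_K)_0\;\cong\;\Ker\bigl(\spe:(\Pic X_\Kb)_\Gamma\to M_\Gamma\bigr),
\end{equation}
the $p$-primary part included. This is a case of Theorem~\ref{T3}, which covers other surfaces of geometric genus zero as well.

In arbitrary dimension, and with no condition on the geometry of $X_K$, \emph{the kernel of $\gamma$ consists of the classes which are norms from every finite unramified extension of $K$} (Theorem~\ref{T1}). Dalawat's theorem follows, in every dimension and under a weaker hypothesis on inertia; so does the bijectivity of $\gamma$ whenever $X_\Kt$ is stably rational (Theorem~\ref{T2}). For geometrically rational surfaces, Theorem~\ref{T4} says exactly when $\gamma$ is bijective. Two examples close the paper. The first applies \eqref{main} to cubic surfaces, which are wildly ramified when $p=3$. The second is a geometrically rational threefold, with trivial Galois action on its Picard group, for which $\gamma$ is not injective.

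\section{Notation and hypotheses}

Besides the notation above, we use the following.
\begin{center}
\begin{tabular}{ll}
$\pi$, $\sigma$ & a uniformiser of $K$, the Frobenius automorphism of $\Kt|K$;\\
$K_m$, $\oo_m$, $k_m$ & the unramified extension of degree $m$, its integers, its residue field;\\
$\Xt$ & the base change of $X$ to the ring of integers of $\Kt$;\\
$F$, $\Ft$ & the function fields of $X_K$ and $X_\Kt$;\\
$Z_i$, $A_i$ & the groups of cycles and of cycle classes of dimension $i$;\\
$N_{L|K}$ & the direct image of cycles under $X_L\to X_K$;\\
$\Hom_k$ & the group of $\Gal(\kt|k)$-equivariant homomorphisms.
\end{tabular}
\end{center}
The schemes $X_{\oo_m}$ and $\Xt$ are regular. Each $Z\in S$, with its reduced structure, is thus a Cartier divisor on $\Xt$. Nothing is assumed about the singularities or the multiplicities of $X_k$. An integral closed subscheme of dimension $1$ of $X$ is either \emph{vertical} (contained in $X_k$) or \emph{horizontal} (finite and flat over $\oo$, hence local). The group of \emph{universal norms} is
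\[
U(X_K)=\bigcap_{m\ge1}N_{K_m|K}A_0(X_{K_m}).
\]
The degree of a norm from $K_m$ is divisible by $m$, so $U(X_K)$ is also the intersection of the groups $N_{K_m|K}A_0(X_{K_m})_0$.

The dimension $d$ is arbitrary in \no~1 and \no~2. In \no~3 we take $d=2$, and in \no~4 we assume:
\begin{quote}
(H) \emph{$d=2$, the Albanese map $A_0(X_\Kb)_0\to\Alb(\Kb)$ is injective, and the Albanese variety $\Alb$ of $X_K$ has potentially good reduction.}
\end{quote}
Geometrically rational surfaces satisfy (H). The injectivity in (H) forces $p_g=0$, by Mumford's theorem. The converse is Bloch's conjecture, known for surfaces not of general type \cite{BKL}. A general proof has been announced in \cite{OA}; we do not use it.

\section{Horizontal cycles and relative curves}

For a $1$-cycle $c$ on $X$ and for $Z\in S$, let $\psi(c)(Z)$ be the intersection number of $Z$ with the pull-back $\tilde c$ of $c$ to $\Xt$. For an integral $C$, this is the length of $\widetilde C\cap Z$ if $C$ is horizontal, and the degree of $\cO_\Xt(Z)$ on $\widetilde C$ if $C$ is vertical. Intersection with a Cartier divisor respects rational equivalence \cite[Chapters 2 and 20]{Fu}, so we have a map
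\[
\psi:A_1(X)\to\Hom_k(\Z^S,\Z).
\]
It induces \eqref{gamma} through the exact sequence $A_1(X_k)\to A_1(X)\to A_0(X_K)\to0$. For $d=2$ this is the map $\gamma$ of \cite{Da}, and the next lemma is proved there.

\begin{lemma}\label{onto}
The maps $\psi$ and $\gamma$ are surjective.
\end{lemma}
\begin{proof}
Let $Y$ be a reduced irreducible component of $X_k$, let $k_Y$ be the algebraic closure of $k$ in $k(Y)$, and let $b_Y$ be the characteristic function of the set of $Z\in S$ above $Y$. The $b_Y$ form a basis of $\Hom_k(\Z^S,\Z)$. Take a smooth closed point $y$ of $Y$ lying on no other component. Complete a local equation $g$ of $Y$ to a regular system of parameters $(g,t_1,\dots,t_d)$ of $\cO_{X,y}$. The $t_i$ define a horizontal curve $C$ with $\psi(C)=[k(y):k_Y]\,b_Y$. By the Lang--Weil estimates, the integers $[k(y):k_Y]$ have no common factor.
\end{proof}

\begin{lemma}\label{move}
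Every class in $A_1(X)$ contains a horizontal cycle.
\end{lemma}
\begin{proof}
This is a standard moving lemma (cf.~\cite{SS1}). Let $\eta$ be the generic point of a vertical curve $C$. The ring $\cO_{X,\eta}$ is regular of dimension $d$. If $d\ge2$, let $t_1,t_2$ be part of a regular system of parameters. The elements $t_1+t_2^j$ ($j\ge1$) are pairwise non-associate primes, so one of them does not divide $\pi$; the quotient by it is regular. Repeating this, we find an integral closed subscheme of dimension $2$ of $X$ which is flat over $\oo$, contains $C$, and is regular at $\eta$. On its normalisation, choose a rational function of order $1$ at $\eta$ and of order $0$ at the other generic points of the closed fibre. The direct image of its divisor is the sum of $C$ and a horizontal cycle.
\end{proof}

We now place a cycle on a relative curve. Hypersurface sections are used for this purpose in \cite{SS1}; for the passage to a product with a projective space, compare \cite{KEW} and Bloch's appendix to \cite{EW}. We need our curve to be regular only along the cycle, which is why $X_k$ may be arbitrary.

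\begin{lemma}\label{bertini}
Let $z\in\Ker\gamma$. There are a projective flat $\oo$-scheme $W$ of pure relative dimension $1$, an $\oo$-morphism $h:W\to X$, and a line bundle $\cL$ on $W$ of degree $0$ on every irreducible component of $W_\kt$, such that $z=h_*(c_1(\cL)\cap[W_K])$.
\end{lemma}
\begin{proof}
The class $z$ lifts to an element of $\Ker\psi$, which Lemma~\ref{move} represents by a horizontal cycle $c=\sum n_jC_j$. The disjoint union of the normalisations of the $C_j$ is finite over $\oo$. It is therefore a closed subscheme of some $\PP^a_\oo$, and hence of $X\times\PP^a$. The components of the geometric closed fibre of $X\times\PP^a$ are the $Z\times\PP^a$, and by the projection formula the lifted cycle is still killed by $\psi$. Replacing $X$ by $X\times\PP^a$, we may suppose that $C=\bigcup C_j$ is regular. Fix an embedding $X\subset\PP^b_\oo$.

We construct closed subschemes $X=W_d\supset W_{d-1}\supset\dots\supset W_1\supset C$, each a hypersurface section of the previous one, such that
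\begin{itemize}
\item[(a)] $W_i$ is regular of dimension $i+1$ at the closed points of $C$;
\item[(b)] $W_{i,\kt}\cap Z$ is irreducible of dimension $i$ for every $Z\in S$.
\end{itemize}
Suppose $W_i$ given, with $i\ge2$. Let $r$ be the rank of $C$ over $\oo$ and $s$ the number of its closed points. For large $e$, the forms of degree $e$ over $\oo$ map onto the free module $H^0(C,\cO(e))$. Those vanishing on $C$ thus form a direct summand $E_e$ of corank $r$, and $E_e/\pi$ is a subspace of codimension $r$ in the space of forms over $k$. For a closed point $x\in C$, let $\mathcal N_x\ne0$ be the fibre at $x$ of the conormal bundle of $C$ in $W_i$. By Serre vanishing, $E_e/\pi\to\bigoplus_x\mathcal N_x(e)$ is surjective for large $e$. So a proportion at least $|k|^{-r}2^{-s}$ of the forms of degree $e$ over $k$ lie in $E_e/\pi$ and are nonzero in every $\mathcal N_x(e)$. Any lift to $E_e$ of such a form gives a section satisfying (a).

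On the other hand, Charles and Poonen \cite[Theorem 1.2 and Lemma 3.1]{CP} prove the following for an irreducible subscheme of dimension at least $2$ of $\PP^b_\kt$: the proportion of the forms of degree $e$ \emph{over $k$} which do not vanish identically on it, and which cut it in an irreducible set, tends to $1$ as $e\to\infty$. Applying this to the finitely many $W_{i,\kt}\cap Z$, we can meet (a) and (b) together.

Put $W=W_1$. It is cut out by $d-1$ equations in the regular scheme $X$, and $W_k$ has dimension $1$. At each closed point these equations and $\pi$ form a regular sequence, so $W$ is flat over $\oo$. For the same reason, the scheme-theoretic intersection $W_Z$ of $Z$ with the pull-back of $W$ to $\Xt$ is a Cohen--Macaulay curve. By (a), the $C_j$ are Cartier divisors on $W$, and $\cL=\cO_W(\sum n_jC_j)$ represents $z$. The divisor $C_j$ restricts on $W_Z$ to the finite scheme $\widetilde C_j\cap Z$. Hence $\deg(\cL|_{W_Z})=\psi(c)(Z)=0$. Since $W_Z$ is irreducible, $\cL$ also has degree $0$ on $(W_Z)_{\rm red}$. Every irreducible component of $W_\kt$ is of this form.
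\end{proof}

\section{Norms from unramified extensions}

The next lemma is the usual application of Lang's theorem to norms; compare Mazur \cite[\S4]{Ma} for abelian varieties.

\begin{lemma}\label{lang}
Let $W$ be a projective flat $\oo$-scheme of pure relative dimension $1$, and let $\cL$ be a line bundle of degree $0$ on every irreducible component of $W_\kt$. For every $m$, the bundle $\cL$ is the norm of a line bundle on $W'=W_{\oo_m}$.
\end{lemma}
\begin{proof}
The identity component $J$ of the Picard scheme of $W_k$ is a smooth connected group, and it contains the class of $\cL|_{W_k}$ \cite[8.2/3, 8.4/2, 9.2/13]{BLR}. Its points over a finite field are isomorphism classes of line bundles, since finite commutative rings have trivial Brauer group. The norm $R_{k_m|k}J_{k_m}\to J$ is surjective, and its kernel becomes $J^{m-1}$ over $\kt$. By Lang's theorem, $J(k_m)\to J(k)$ is surjective. This solves the problem modulo $\pi$.

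Write $W_{(i)}$ for the reduction of $W$ modulo $\pi^i$. As $\dim W_k=1$, there are exact sequences
\[
H^1(W_k,\cO)\to\Pic W_{(i+1)}\to\Pic W_{(i)}\to0,
\]
and likewise for $W'$. On the left-hand terms the norm induces the trace $H^1(W_k,\cO)\otimes_kk_m\to H^1(W_k,\cO)$, which is surjective. A solution modulo $\pi^i$ can therefore be lifted, and then corrected to a solution modulo $\pi^{i+1}$. Grothendieck's existence theorem gives a line bundle $\cM$ on $W'$ whose norm is isomorphic to $\cL$ on each $W_{(i)}$. The sets of these isomorphisms are finite, so we can choose them compatibly. The norm of $\cM$ is then isomorphic to $\cL$.
\end{proof}

\begin{proposition}\label{norms}
We have $\Ker\gamma=U(X_K)$.
\end{proposition}
\begin{proof}
Let $z\in\Ker\gamma$. Take $W,h,\cL$ as in Lemma~\ref{bertini}, and a line bundle $\cM$ on $W_{\oo_m}$ of norm $\cL$. Then $z=N_{K_m|K}h_*(c_1(\cM)\cap[W_{K_m}])$. Thus $z\in U(X_K)$.

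Conversely, suppose that $\sigma^{m_0}$ acts trivially on $S$, and let $m=em_0$. If $c$ is the direct image of a $1$-cycle $c'$ on $X_{\oo_m}$, then
\[
\psi(c)=\sum_{0\le i<m}\sigma^i\psi(c')=e\sum_{0\le i<m_0}\sigma^i\psi(c')\in e\Hom_k(\Z^S,\Z).
\]
So $\gamma(U(X_K))\subset eB(X)$ for all $e\ge1$. As $B(X)$ is finitely generated, $\gamma(U(X_K))=0$.
\end{proof}

\section{The specialisation of curves}

Now let $d=2$, and let $P$ be the N\'eron--Severi group of $X_\Kb$. An integral curve $D\subset X_\Kb$ is defined over a finite extension $L$ of $K$. Take its closure over the ring of integers of $L$, and let $\spe(D)\in Z_1(X_\kt)$ be the cycle of the geometric closed fibre. This does not depend on $L$. The resulting map on cycles is $\Gamma$-equivariant and respects rational equivalence \cite[\S20.3]{Fu}.

\begin{lemma}\label{fg}
The group $M$ is finitely generated, and $\spe$ induces a map $P\to M$.
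\end{lemma}
\begin{proof}
The group $M$ is generated by finitely many curves together with the images of the N\'eron--Severi groups of desingularisations of the $Z\in S$. The divisible group $\Pic^0X_\Kb$ therefore maps to $0$ in $M$.
\end{proof}

We call
\[
V(X)=\Ker(\spe:P_\Gamma\to M_\Gamma)
\]
the group of \emph{vanishing curves}.

Let $\beta\in H^2_{\rm fppf}(Y,\mu_n)$ be a class on a scheme $Y$. Let $C$ be an integral proper curve over an algebraically closed field, with a morphism to $Y$. On the normalisation $C'$ of $C$ we have $H^2_{\rm fppf}(C',\mu_n)=(\Pic C')/n=\Z/n$. Denote by $\beta\cdot C\in\Z/n$ the pull-back of $\beta$, and extend this to $1$-cycles by linearity. This degree is compatible with direct images of cycles and with extensions of the algebraically closed field. If $\beta$ is the class of a line bundle, it is the usual degree modulo $n$.

\begin{lemma}\label{degree}
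For any $n\ge1$ and $\beta\in H^2_{\rm fppf}(X,\mu_n)$, the map $C\mapsto\beta\cdot C$ on $Z_1(X_\kt)$ factors through $M_\Gamma$. Moreover $\beta\cdot D=\beta\cdot\spe(D)$ for every divisor $D$ on $X_\Kb$.
\end{lemma}
\begin{proof}
The map is $\Gamma$-invariant because $\beta$ is defined on $X$. Let $R$ be an $\oo$-algebra which is an excellent henselian discrete valuation ring with algebraically closed residue field. Let $\cC\subset X_R$ be an integral closed subscheme, flat of relative dimension $1$ over $R$. We claim that $\beta$ has the same degree on the two geometric fibres of $\cC$. By compatibility with direct images, we may replace $\cC$ by a desingularisation. A regular proper flat curve over such a ring has trivial Brauer group, by Artin's theorem \cite[Th\'eor\`eme 3.1]{Gr}. Hence $\beta$ becomes the class of a line bundle, whose degree is the same on both fibres.

Taking for $R$ the strict henselisations of a smooth curve over $\kt$ at its closed points, we see that the degree is constant in algebraic families of curves on $X_\kt$. Taking for $R$ the ring of integers of a finite extension of $\Kt$ gives the last assertion.
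\end{proof}

In the other direction we use $K_2$. Recall the theorem of Merkurjev and Suslin \cite{MS}: $K_2(E)/n=H^2(E,\Z/n(2))$ for every field $E$ of characteristic $0$. Let $\chi_n\in H^1(K,\Z/n)$ be the unramified character with $\chi_n(\sigma)=1$, and write $(f)$ for the Kummer class of a function~$f$.

\begin{lemma}\label{symbol}
Let $L|K$ be of degree $n$, and let $D$ be a divisor on $X_L$ with $N_{L|K}D=\dv(f)$, where $f\in F^\times$. If $\chi_n\cup(\pi)\cup(f)=0$ in $H^3(F,\Z/n(2))$, then $\spe(D)=0$ in $M_\Gamma$.
\end{lemma}
\begin{proof}
The group $\Gal(\Ft|F)=\Zh$ has cohomological dimension $1$. The Hochschild--Serre spectral sequence thus gives an injection
\[
(K_2(\Ft)/n)/(\sigma-1)=H^1\bigl(\Zh,H^2(\Ft,\Z/n(2))\bigr)\hookrightarrow H^3(F,\Z/n(2)),
\]
which sends $\{\pi,f\}$ to $\pm\chi_n\cup(\pi)\cup(f)$. Consequently
\begin{equation}\label{ktwo}
\{\pi,f\}=(\sigma-1)a+nb\qquad\text{with }a,b\in K_2(\Ft).
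\end{equation}
For $Z\in S$ let $\partial_Z:K_2(\Ft)\to\kt(Z)^\times$ be the tame symbol, and put
\[
\rho=\sum_{Z\in S}\dv_Z\circ\,\partial_Z:K_2(\Ft)\to Z_1(X_\kt).
\]
This map is equivariant, and its values are rationally equivalent to $0$ on $X_\kt$. The divisors of the tame symbols of $\{\pi,f\}$ along \emph{all} the prime divisors of $\Xt$ add up to $0$ \cite{Ka}. Along a prime divisor which is flat over $\oo$ and on which $f$ has order $e$, the tame symbol is $\pi^{\pm e}$, with a sign fixed by convention. The divisor of $\pi$ there is the cycle of the closed fibre. Hence $\rho\{\pi,f\}=\pm\spe(\dv f)$.

Over $\Kb$, the divisor $\dv f$ is a sum of $n$ conjugates of $D$. So \eqref{ktwo} gives $n\spe(D)=\pm n\rho(b)$ in $Z_1(X_\kt)_\Gamma$. This last group is free, with the orbits of integral curves as a basis. We may therefore cancel $n$, and $\spe(D)=\pm\rho(b)$ vanishes in $M_\Gamma$.
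\end{proof}

\section{Comparison with the cycle class}

\emph{Throughout this section we assume} (H). The Albanese kernel
\[
T(X_K)=\Ker\bigl(A_0(X_K)_0\to\Alb(K)\bigr)
\]
dies over $\Kb$, so it is a torsion group. Cohomology with coefficients in $\Zh(j)$ means the inverse limit of the cohomology with coefficients in $\Z/n(j)$. We use it only where the latter groups are finite, so exact sequences pass to the limit. We rely on three known results.
\begin{itemize}
\item[(A)] Cup product gives a perfect pairing $\langle\ ,\ \rangle$ between $H^4(X_K,\Z/n(2))$ and $H^2(X_K,\mu_n)$, with values in $\frac1n\Z/\Z$ (Poincar\'e and Tate duality, see \cite[\S2.1]{EW}). On the classes of zero-cycles it is the Brauer--Manin pairing.
\item[(B)] Since $p_g=0$ and $\Alb$ has potentially good reduction, the cycle map $\cl:A_0(X_K)\to H^4(X_K,\Zh(2))$ is injective on the torsion subgroup (Saito \cite[Theorem A]{Sa}).
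\item[(C)] The Brauer--Manin map $A_0(X_K)_0\to\Hom(\Br X_K/(\Br K+\Br X),\Q/\Z)$ is surjective (Saito and Sato \cite[Theorem 1.1.3]{SS2}; the purity assumed there holds because $\dim X=3$).
\end{itemize}

For $L|K$ finite, let $u_L\in H^2(L,\Zh(1))$ be the class whose image in $H^2(L,\mu_n)$ has invariant $1/n$ for every $n$. The corestriction of $u_L$ is $u_K$, the restriction of $u_K$ is $[L:K]u_L$, and $u_K$ reduces modulo $n$ to $\pm\chi_n\cup(\pi)$. For a divisor $D$ on $X_L$, put
\[
\iota(D)=\cores_{L|K}(\cl(D)\cup u_L)\in H^4(X_K,\Zh(2)).
\]
The projection formula gives
\begin{equation}\label{pair}
\langle\iota(D),\alpha\rangle=(\alpha\cdot D)/n\qquad(\alpha\in H^2(X_K,\mu_n)).
\end{equation}
By (A), $\iota(D)$ depends only on the class of $D$ in $P_\Gamma$. We extend $\iota$ to $P_\Gamma\otimes\Zh$, a group which contains $P_\Gamma$ and has the same torsion. Put $\Pi=H^3(X_\Kb,\Zh(2))$, and let $H^4_0$ be the kernel of $H^4(X_K,\Zh(2))\to H^4(X_\Kb,\Zh(2))$.

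\begin{lemma}\label{hs}
There is an exact sequence
\[
H^0(K,\Pi)\to P_\Gamma\otimes\Zh\xrightarrow{\ \iota\ }H^4_0\to H^1(K,\Pi),
\]
whose first term is finite. The kernel of the resulting map $\lambda:A_0(X_K)_0\to H^1(K,\Pi)$ is contained in $T(X_K)$, and is equal to it when $P$ is torsion-free.
\end{lemma}
\begin{proof}
Since $p_g=0$, we have $H^2(X_\Kb,\Zh(2))=P\otimes\Zh(1)$. Local duality identifies $H^2(K,P\otimes\Zh(1))$ with $P_\Gamma\otimes\Zh$, the class of a divisor $D$ on $X_L$ corresponding to $\cores_{L|K}(D\cup u_L)$. As $K$ has cohomological dimension $2$, the sequence is then read off from the Hochschild--Serre spectral sequence.

By Poincar\'e duality, $\Pi$ is an extension of the full Tate module of $\Alb$ by a finite group of the same order as $P_{\rm tors}$. The group $\Alb(K)_{\rm tors}$ is finite, hence so is $H^0(K,\Pi)$. The image of $\lambda(z)$ in the cohomology of the Tate module is, up to sign, the Kummer class of the Albanese image of $z$. The Kummer map is injective because $\Alb(K)$ is profinite. The last assertion follows.
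\end{proof}

It remains to decide which classes $\iota(\xi)$ come from zero-cycles.

\begin{proposition}\label{direct}
If $\xi\in V(X)$, then $\iota(\xi)=\cl(z)$ for some $z\in A_0(X_K)_0$.
\end{proposition}
\begin{proof}
View $\iota(\xi)$ as a character of $H^2(X_K,\Q/\Z(1))$. By \eqref{pair} it kills the classes coming from $K$. By \eqref{pair} and Lemma~\ref{degree}, it kills the image of $H^2_{\rm fppf}(X,\mu_n)$ for every $n$. Since $X$ is regular, $\Pic X\to\Pic X_K$ is surjective and $\Br X$ is torsion. The Kummer sequence now shows that $\iota(\xi)$ is a character of $\Br X_K/(\Br K+\Br X)$. By (C) this character is given by some $z\in A_0(X_K)_0$, and $\cl(z)=\iota(\xi)$ by (A).
\end{proof}

The converse needs two lemmas. The first is a familiar step in Bloch's method for torsion cycles (cf.~\cite{Sa}).

\begin{lemma}\label{coniveau}
The map $H^3(X_K,\Zh(2))\to H^3(F,\Z/n(2))$ is zero for every $n$.
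\end{lemma}
\begin{proof}
We may work with one prime $\ell$, possibly equal to $p$. Choose a finite extension $L|K$ over which $\Alb$ has good reduction and over which divisors $D_i$ generating $P$ are defined. Three terms of the Hochschild--Serre spectral sequence contribute to $H^3(X_L,\Q_\ell(2))$.

The term $H^0(L,H^3(X_\Kb,\Q_\ell(2)))$ vanishes since $\Alb(L)_{\rm tors}$ is finite. By local duality, $H^2(L,H^1(X_\Kb,\Q_\ell(2)))$ is the space of coinvariants of the rational Tate module of the Picard variety, and it vanishes too. Indeed, an invariant linear form factors through the \'etale Tate module of the reduction; for $\ell=p$ this follows from Tate's theorem on homomorphisms of $p$-divisible groups \cite{Ta}. Frobenius has no eigenvalue $1$ on that module, because the reduction has finitely many rational points.

The remaining term is $H^1(L,\Q_\ell(1))\otimes P$. So $H^3(X_L,\Q_\ell(2))$ is spanned by products of the $\cl(D_i)$ with classes from $L$, and these vanish away from the $D_i$. Taking corestrictions, we see that any $a\in H^3(X_K,\Z_\ell(2))$ is killed by some $\ell^s$ on a dense open set. The image of $a$ in $H^3(F,\Z/\ell^r(2))$ therefore dies in $H^3(F,\Z/\ell^{r+s}(2))$. But the map between these two groups is injective, since $H^2(F,\Z/\ell^{r+s}(2))\to H^2(F,\Z/\ell^s(2))$ is surjective by Merkurjev--Suslin.
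\end{proof}

\begin{lemma}\label{choice}
Let $\xi\in P_\Gamma$ be a torsion element. There are a finite extension $L|K$, of degree divisible by any prescribed positive integer, and a divisor $D$ on $X_L$ of class $\xi$, such that $N_{L|K}D$ is principal.
\end{lemma}
\begin{proof}
Start with any $D$ of class $\xi$, defined over a Galois extension $L$ such that $\Gal(\Kb|L)$ acts trivially on $P$. Replacing $L$ by an extension of degree $e$ multiplies $N_{L|K}D$ by $e$. The norm $P\to P$ factors through $P_\Gamma$, so $N_{L|K}D$ is torsion in $P$. After enlarging $L$, it lies in the divisible group $\Pic^0X_\Kb$. Choose an algebraically trivial divisor $D'$ with $[L:K]D'\sim N_{L|K}D$. This relation survives when $L$ is enlarged, so we may suppose $D'$ defined over $L$. Taking norms shows that $N_{L|K}(D-D')$ is torsion in $\Pic X_K\subset\Pic X_\Kb$. Replace $D$ by $D-D'$ and enlarge $L$ once more.
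\end{proof}

\begin{proposition}\label{converse}
Let $\xi\in P_\Gamma\otimes\Zh$. If $\iota(\xi)=\cl(z)$ for some $z\in A_0(X_K)_0$, then $\xi$ is a torsion element of $V(X)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{hs} we have $\lambda(z)=0$, so $z$ is torsion. As $\Ker\iota$ is finite, $\xi$ is torsion, and so lies in $P_\Gamma$. Take $L$ and $D$ as in Lemma~\ref{choice}, with $N_{L|K}D=\dv(f)$ and with $n=[L:K]$ killing $z$.

Represent $z$ by a cycle. Choose a closed curve $\Sigma\subset X_K$, possibly reducible, which contains the support of $z$ and the image of the support of $D$, and on which $nz$ is rationally equivalent to $0$. Consider the exact sequence
\[
H^3(X_K,\Zh(2))\to H^3(X_K-\Sigma,\Zh(2))\xrightarrow{\ \delta\ }H^4_\Sigma(X_K,\Zh(2))\to H^4(X_K,\Zh(2)).
\]
The cycle classes with supports give a lift $\cl_\Sigma(z)$ of $\cl(z)$ and a lift $w=\cores_{L|K}(\cl_\Sigma(D)\cup u_L)$ of $\iota(\xi)$. By hypothesis, $w-\cl_\Sigma(z)=\delta y$ for some $y$. By the choice of $\Sigma$, we have $n\cl_\Sigma(z)=0$. Since $u_K$ restricts to $nu_L$, the projection formula gives
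\[
\delta(ny)=nw=\cl_\Sigma(\dv f)\cup u_K=\pm\delta\bigl((f)\cup u_K\bigr).
\]
Thus $(f)\cup u_K\mp ny$ extends to $X_K$. Reducing modulo $n$ and applying Lemma~\ref{coniveau}, we get $\chi_n\cup(\pi)\cup(f)=0$ in $H^3(F,\Z/n(2))$. Lemma~\ref{symbol} gives $\spe(\xi)=0$.
\end{proof}

\section{Consequences and examples}

\begin{theorem}\label{T1}
For every regular projective flat $\oo$-scheme $X$ with geometrically integral generic fibre of dimension $d\ge1$, the sequence
\[
0\to U(X_K)\to A_0(X_K)\xrightarrow{\ \gamma\ }B(X)\to0
\]
is exact. In particular $B(X)$ depends only on $X_K$.
\end{theorem}
\begin{proof}
Combine Lemma~\ref{onto} and Proposition~\ref{norms}.
\end{proof}

Let $\varphi:A_0(X_K)_0\to\Ext^1_K(\Pic X_\Kb,\Kb^\times)$ be the characteristic homomorphism of \cite{CTS}. The main theorem of \cite{Da} is case (b) below, with $d=2$ and with $I$ acting trivially.

\begin{theorem}\label{T2}
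In any dimension, $\gamma$ is an isomorphism in each of the following cases:
\begin{itemize}
\item[\rm(a)] $A_0(X_{K_m})_0=0$ for one value of $m$; this holds if $X_\Kt$ is stably rational over $\Kt$;
\item[\rm(b)] $\Pic X_\Kb$ is free of finite rank, $H^1(I,\Pic X_\Kb)=0$, and $\varphi$ is injective.
\end{itemize}
\end{theorem}
\begin{proof}
We must show that $U(X_K)=0$. This is clear in case (a). If $X_\Kt$ is stably rational, so is some $X_{K_m}$, and $A_0$ is a stable birational invariant of smooth projective varieties.

In case (b), put $\Lambda=\Pic X_\Kb$ and choose $m$ such that $\sigma^m$ acts trivially on the lattice $\Lambda^I$. Then $H^1(k_m,\Lambda^I)=0$, so $H^1(K_m,\Lambda)=0$ by inflation and restriction. By Tate--Nakayama duality, $\Ext^1_{K_m}(\Lambda,\Kb^\times)=0$. Now $\varphi(c)$ is the image, under a connecting homomorphism, of the evaluation map $g\mapsto g(c)$ on functions invertible along $c$. Evaluation at a norm is the product of the conjugate evaluations, so $\varphi$ turns $N_{K_m|K}$ into corestriction. Hence $\varphi$ kills $U(X_K)$.
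\end{proof}

\begin{theorem}\label{T3}
Assume {\rm(H)}. The group $V(X)=\Ker(P_\Gamma\to M_\Gamma)$ is finite, and there is an exact sequence
\[
H^0(K,\Pi)\to V(X)\xrightarrow{\ \nu\ }A_0(X_K)_0\xrightarrow{\ \lambda\ }H^1(K,\Pi),
\]
in which $\nu$ is determined by $\cl\circ\,\nu=\iota$. If $P$ is torsion-free, $\nu$ is an isomorphism of $V(X)$ onto the Albanese kernel $T(X_K)$. In particular, \eqref{main} holds for every geometrically rational surface.
\end{theorem}
\begin{proof}
For $\xi\in V(X)$, Proposition~\ref{direct} provides a $z$ with $\cl(z)=\iota(\xi)$. By Lemma~\ref{hs}, any such $z$ lies in the torsion group $\Ker\lambda$, so it is unique by (B). Call it $\nu(\xi)$. Proposition~\ref{converse} shows that the finitely generated group $V(X)$ is torsion, hence finite.

If $\lambda(z)=0$, then $\cl(z)=\iota(\xi)$ for some $\xi\in P_\Gamma\otimes\Zh$, and $\xi\in V(X)$ by Proposition~\ref{converse}. So the image of $\nu$ is $\Ker\lambda$. The same proposition with $z=0$ gives $\Ker\iota\subset V(X)$. Hence $\Ker\nu=\Ker\iota$ is the image of $H^0(K,\Pi)$.

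If $P$ is torsion-free, so is $\Pi$. The finite group $H^0(K,\Pi)$ then vanishes, and $\Ker\lambda=T(X_K)$. For a geometrically rational surface, $\Alb=0$ and $P=\Pic X_\Kb$ is free.
\end{proof}

\begin{theorem}\label{T4}
Suppose that $d=2$, that $A_0(X_\Kb)_0=0$ and that $P$ is torsion-free. Then $\nu$ identifies the image of $\Ker(P_I\to M)$ in $P_\Gamma$ with $\Ker\gamma$. Thus $\gamma$ is an isomorphism if and only if this image is zero.
\end{theorem}
\begin{proof}
Theorem~\ref{T3} applies to every $X_{\oo_m}$, with the same groups $P$ and $M$. Both $\cl$ and $\iota$ commute with corestriction. So $N_{K_m|K}$ corresponds to the natural map $V(X_{\oo_m})\to V(X)$. When $m$ is sufficiently divisible, $\sigma^m$ acts trivially on the finitely generated groups $P_I$ and $M$, and then $V(X_{\oo_m})=\Ker(P_I\to M)$. Apply Theorem~\ref{T1}.
\end{proof}

\begin{example}
Suppose that $K$ contains a primitive cube root of unity $\zeta$; the prime $p$ is arbitrary. For $a_1,a_2,a_3\in\oo^\times$, let $X\subset\PP^3_\oo$ be given by
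\[
w^3=x_1x_2x_3+\pi(a_1x_1^3+a_2x_2^3+a_3x_3^3).
\]
The generic fibre is smooth, since $1+27\pi^3a_1a_2a_3\ne0$. The closed fibre is singular only at three coordinate points, where the coefficient of $\pi$ is a unit; so $X$ is regular. As $X_\kt$ is integral, $B(X)=\Z$. We claim that
\[
A_0(X_K)_0\cong\begin{cases}\Z/3&\text{if $a_1/a_2$ and $a_1/a_3$ are cubes in $K$,}\\0&\text{otherwise.}\end{cases}
\]

The surface $X_\kt$ is toric. The group $M$ is generated by the lines $l_i=\{x_i=w=0\}$, with the relations $3l_i=l_1+l_2+l_3$, and $\Gamma$ acts trivially on it. By Hensel's lemma, $1+27\pi^3a_1a_2a_3=\mu^3$ for some $\mu\in\oo$. Let $R_i$ be the set of cube roots of $\pi a_i$; the extension $K(R_i)|K$ is cyclic of degree $3$, and wildly ramified if $p=3$. For $\{i,j,l\}=\{1,2,3\}$, $r_j\in R_j$ and $r_l\in R_l$, the equations
\[
x_i=3r_jr_l(r_jx_j+r_lx_l),\qquad w=\mu(r_jx_j+r_lx_l)
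\]
define a line $[r_j,r_l]$ of $X_\Kb$, which specialises to $l_i$. These are the $27$ lines. The $45$ coplanar triples are the $18$ triples $\{[\zeta^er_j,\zeta^{\pm e}r_l]\}_{e\in\Z/3}$ and the $27$ triples $\{[r_1,r_2],[r_2,r_3],[r_3,r_1]\}$; the latter lies in the plane $(1+3r_1r_2r_3)w=\mu\sum r_ix_i$.

Let $h$ be the class of a plane section. It has infinite order in $M$, so $V(X)$ is also the kernel of $(P/h)_\Gamma\to M/h$. A character of $P/h$ is a function $u$ from the $27$ lines to $\Q/\Z$ with sum $0$ on each coplanar triple. The last $27$ conditions say that $u[r_i,r_{i+1}]=b_i(r_i)-b_{i+1}(r_{i+1})$ for some functions $b_i:R_i\to\Q/\Z$, with indices modulo $3$. The first $18$ then say that $\sum_{r\in R_i}b_i(r)$ does not depend on $i$.

The character $u$ is $\Gamma$-invariant exactly when, for each $g\in\Gamma$, the difference $\theta(g)=b_i(gr)-b_i(r)$ is independent of $i$ and $r$. It comes from $M/h$ exactly when the $b_i$ are constant, that is, when $\theta=0$. The function $\theta$ is a character of $\Gamma$ which factors through each of the three groups $\Gal(K(R_i)|K)$. Every such character occurs: fix $r_i\in R_i$ and put $b_i(gr_i)=\theta(g)$. So the dual of $V(X)$ has order $3$ if the three fields $K(R_i)$ coincide, and is zero otherwise. The claim follows from Kummer theory and Theorem~\ref{T3}.
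\end{example}

\begin{example}
\emph{For $p\ge5$ there is an $X$ with $d=3$ such that $X_\Kb$ is rational, $\Gamma$ acts trivially on $\Pic X_\Kb=\Z^2$, and $\gamma$ is not injective.} Products with projective spaces give the same in every dimension $d\ge3$. We use a quadric surface bundle. Zero-cycles on such bundles are studied through reduced norms in \cite{CTSk}, and Parimala and Suresh \cite{PS} found among them threefolds with zero-cycles invisible to the Brauer group. Here the cycle must also be invisible to $B(X)$.

Let $t$ be the coordinate on $\PP^1$. Regard
\[
f_0=-t,\qquad f_1=1+t^2,\qquad f_2=-t+\pi(1+t^2),\qquad f_3=1+t+t^2
\]
as binary quadratic forms, and let $X_0\subset\PP^1_\oo\times\PP^3_\oo$ be given by
\begin{equation}\label{quadric}
f_0x_0^2+f_1x_1^2+\pi w=0,\qquad\text{where } w=f_2x_2^2+f_3x_3^2 .
\end{equation}
It is stable under $t\mapsto1/t$. The generic fibre is smooth, because $f_0f_1f_2f_3$ has eight distinct zeros on $\PP^1_\Kb$. It is rational over $\Kb$ by Tsen's theorem. By the Lefschetz theorem, its geometric Picard group is that of $\PP^1\times\PP^3$.

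\smallskip\noindent\emph{The model.} The scheme $X_0$ is regular outside the smooth curve $E=\{x_0=x_1=\pi=w=0\}$. Blow up $E$. The exceptional divisor is the quadric bundle over $E$ defined by \eqref{quadric}, read as a quadratic form in $(x_0,x_1,\pi,w)$. Since $f_1$ has simple zeros on $E$, this divisor is smooth except at the vertices of the two cones above $t=0$ and $t=\infty$. The blow-up is therefore regular away from these two points. At the first of them, put $x_2=1$ and $(x_1,\pi,w)=x_0(x',\pi',w')$. In the regular parameters $(x_0,x',\pi',w',x_3)$ of the blown-up ambient space, the equation is
\[
x_0w'-(1+t^2)x_0\pi'+\pi'w'+f_1x'^2-f_3x_3^2=0 .
\]
Its quadratic part is nondegenerate, so blowing up the point resolves it. The same holds at $t=\infty$ by symmetry. Let $X$ be the resulting regular model.

\smallskip\noindent\emph{An invariant.} Let $\omega:k^\times\to\{\pm1\}$ be the quadratic character. For a closed point $x$ of $X_K$ or of $\PP^1_K$, put $\varepsilon(x)=\omega(N_{K(x)|K}\,t(x)\bmod\pi)$ if $t(x)$ is a unit, and $\varepsilon(x)=1$ otherwise. Extend $\varepsilon$ multiplicatively to zero-cycles; it is compatible with the direct image to $\PP^1_K$. We show that it factors through $A_0(X_K)$.

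Let $v$ be the Gauss valuation of $K(t)$. For $g\in K(t)^\times$, let $\bar g\in k(t)^\times$ be the reduction of $\pi^{-v(g)}g$. Let $c_0(g)$ and $c_\infty(g)$ be the leading coefficients of $\bar g$ as a Laurent series in $-t$ and in $-1/t$ respectively. Then
\begin{equation}\label{recip}
\varepsilon(\dv g)=\omega\bigl(c_0(g)/c_\infty(g)\bigr).
\end{equation}
This is clear for constants, so it suffices to check it for an irreducible polynomial $g=\prod(\tau_i-t)$. If the $\tau_i$ are units, both sides equal $\omega(\prod\tau_i\bmod\pi)$. Otherwise $\bar g$ is a monomial, and both sides equal $1$.

A principal cycle on a curve contained in a fibre of $X_K\to\PP^1_K$ has direct image $0$. For any other integral curve $C$, the direct image is $\dv g$, where $g$ is a norm from $K(C)$. Let $K^\dagger\supset K(t)$ be the fraction field of the $\pi$-adic completion of $\oo[[t]][1/t]$. It has uniformiser $\pi$ and residue field $k((t))$. The elements $f_1$, $f_3$ and $f_2/f_0$ are squares in $K^\dagger$. Over this field, the form \eqref{quadric} is therefore the norm form $\langle1,-t,\pi,-\pi t\rangle$ of the quaternion algebra $(t,-\pi)$. It is isotropic over each factor of $K(C)\otimes_{K(t)}K^\dagger$. These factors thus split the algebra, and $g$ is a reduced norm:
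\[
g=(y_0^2-ty_1^2)+\pi(y_2^2-ty_3^2),\qquad y_i\in K^\dagger .
\]
Since $\langle1,-t\rangle$ is anisotropic over $k((t))$, it follows that $\bar g=a^2-tb^2$ with $a,b\in k((t))$. Hence $c_0(g)$ is a square. By symmetry $c_\infty(g)$ is a square too, and $\varepsilon(\dv g)=1$ by \eqref{recip}.

\smallskip\noindent\emph{The cycle.} The curve $f_0x_0^2+f_1x_1^2=x_2=x_3=0$ lies in the smooth locus of $X_{0,k}$. It is geometrically integral, and $t$ is not a square in its geometric function field $\kt(t,\sqrt{t(1+t^2)})$. Apply the Weil bounds to the double cover defined by $\sqrt t$ and to its quadratic twist. For large $m$ we get two $k_m$-points of the curve, at which $t$ is respectively a nonzero square and a non-square. Lift them to points $x,x'\in X(\oo_m)$, and let $z=N_{K_m|K}(x-x')$. Both sections meet the closed fibre transversally, and only on the strict transform of $X_{0,k}$, which is geometrically irreducible. So $\gamma(z)=0$, whereas $\varepsilon(z)=-1$.
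\end{example}

The second example shows that the injectivity of $\varphi$ in Theorem~\ref{T2}(b), automatic for geometrically rational surfaces, cannot be omitted for geometrically rational threefolds. It also shows that \eqref{main} does not extend to them, since the coinvariants of $\Pic X_\Kb$ and of its dual have no torsion there. We give no general formula for $U(X_K)$ when $d\ge3$. For surfaces, we have not computed the image of $\lambda$ in Theorem~\ref{T3}, nor treated Albanese varieties without potentially good reduction, for which (B) can fail \cite{PS}.

\end{document}
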